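\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sC}{\mathsf C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Horospheres and finitely generated Kleinian groups]{Failure of Horospherical Rigidity for Finitely Generated Kleinian Groups}
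\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge4$ we construct a Zariski dense discrete free subgroup of $\SO(d,1)$, of finite rank, whose horospherical action has a non-trivial minimal set and a conservative ergodic Radon measure that is singular to all of its geodesic translates. Hence finite generation implies horospherical measure rigidity exactly in dimensions two and three. We also obtain horosphere closures of every Hausdorff dimension in $[d-1,d]$, and finitely presented examples without parabolic elements.
\end{abstract}

\maketitle

On many hyperbolic manifolds of infinite volume, the ergodic Radon measures of the horospherical action obey a dichotomy: such a measure lives on a closed orbit, or else it is quasi-invariant under the geodesic flow and comes from a conformal density. This is known for geometrically finite manifolds \cite{Bu,Ro,Wi}, for their regular covers \cite{Sa1,LS,LL}, and for weakly tame surfaces \cite{Sa2}. See \cite{CK} for recent classification results in higher rank.

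In low dimensions it is enough that the fundamental group be finitely generated. Finitely generated Fuchsian groups are geometrically finite, and Landesberg \cite{La} proved the dichotomy for all finitely generated Zariski dense Kleinian groups in dimension three. He also proved it in every dimension when the injectivity radius is bounded above.

The first counterexamples are due to Dal'bo, Farre, Landesberg and Minsky \cite{DFLM}. Their \emph{loom surfaces}, which build on \cite{Be,FLM}, also gave the first non-trivial horocyclic minimal sets. These surfaces are obtained by placing infinitely many generators one at a time, so they leave open whether the dichotomy holds for all finitely generated groups. We show that it does not, starting in the first dimension not covered by Landesberg's theorem.

\subsection*{Main Results}
Let $G=\SO^\circ(d,1)$ and let $MAN$ be the stabilizer of a point $\infty\in\partial\HH^d$. Here $N\cong\R^{d-1}$ is horospherical, $A=\{a_\tau\}_{\tau\in\R}$ is diagonal and $M\cong\SO(d-1)$. For a torsion-free discrete $\Gamma<G$, these groups act on the right on the frame bundle $\Gamma\backslash G$. The $MN$-orbits project to the horospheres in the unit tangent bundle $\Gamma\backslash G/M$. Let $\mathcal E$ be the set of $\Gamma g$ for which $g\infty$ is a limit point of $\Gamma$.

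\begin{theorem*}
Let $d\ge4$.
\begin{enumerate}[leftmargin=*]
\item There is a Zariski dense discrete subgroup $\Gamma<G$, free of finite rank, with an $N$-minimal set $F\subsetneq\mathcal E$ that meets no closed $MN$-orbit. This set supports an $N$-invariant, ergodic, conservative, infinite Radon measure $\mu$ which vanishes on every $MN$-orbit and satisfies
\[\mu a_\tau\perp\mu\qquad\text{for all }\tau\ne0.\]
Up to scale, $FM$ carries exactly one $MN$-invariant Radon measure.
\item For every $\alpha\in[0,1]$ there is a Zariski dense discrete subgroup $\Gamma<G$, free of finite rank, such that some horosphere in $\Gamma\backslash G/M$ has closure of Hausdorff dimension $d-1+\alpha$.
\end{enumerate}
In both parts, instead of being free, $\Gamma$ may be taken finitely presented, torsion-free and without parabolic elements.
\end{theorem*}

Together with \cite{Ro} and \cite[Theorem 1.1]{La}, this settles the role of finite generation in every dimension.

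\begin{cor*}
The following statement holds if and only if $d\le3$: for every finitely generated Zariski dense discrete $\Gamma<\SO^\circ(d,1)$, each $N$-invariant ergodic Radon measure on $\Gamma\backslash G$ is $A$-quasi-invariant or is carried by a closed $MN$-orbit.
\end{cor*}

\begin{remarks*}\leavevmode
\begin{itemize}[leftmargin=*]
\item For $d=4$ our groups have the form $W*rWr$, where $W$ is a fixed free group or closed surface group and $r$ is a half-turn. The different behaviors are obtained by moving $r$ alone.
\item Fibers of hyperbolic $3$-manifolds are a classical source of pathologies in dimension four \cite{KP,BM,Ka,Po}. In \cite{Ka,Po} a fibered group acquires accidental parabolics inside its fiber, which then has infinitely many cusps. We put an accidental parabolic \emph{outside} the fiber. For other recent pathologies of free Kleinian groups in high dimensions, see \cite{Ray}.
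\item We do not know whether a finitely generated subgroup of a lattice can violate the dichotomy.
\end{itemize}
\end{remarks*}

\subsubsection*{About the proof}
We start with a fibered $3$-manifold group acting on $\HH^4$, with a rank one cusp on which the fibration class does not vanish. In the cover defined by the fiber group $W$, this cusp unwraps to an embedded horoball. A single geodesic $\gamma$ escaping to infinity in that cover can enter the horoball infinitely often, along arcs that we prescribe up to bounded error. A half-turn $r$ fixing $\gamma$ then places one mirror along each arc. In this way one extra generator produces a whole loom. The main work is to show that $\langle W,r\rangle$ is discrete, and that the rest of this group adds nothing essential to the orbit closure.

The sparse configuration of mirrors, the notions of slack and weaving, the summability condition and the use of iterated sumsets come from \cite{DFLM}. Our mirrors are tilted, so we prove the statements about them that we need.

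\section{Setup}

\subsection{Horospheres}
We use the hyperboloid model in $\R^{d,1}$, with the last coordinate timelike. Let $\V$ be the future light cone without the origin, and let $[u]\in\partial\HH^d$ be the \emph{base point} of $u\in\V$. Put
\[\hgt_u(x)=-1/\ip ux\qquad(x\in\HH^d).\]
This is the height in an upper half-space model with $[u]$ at infinity. Its logarithm is $1$-Lipschitz, and $\hgt_{gu}(gx)=\hgt_u(x)$. Given a point $o\in\HH^d$, put $|u|=1/\hgt_u(o)$. Moving $o$ changes $|\cdot|$ by a bounded factor.

If $[v]=\infty$, the map $g\mapsto gv$ identifies $G/MN$ with $\V$. Closed $MN$-invariant subsets of $\Gamma\backslash G$ therefore correspond to closed $\Gamma$-invariant subsets of $\V$. Since $MN$ is unimodular, the same is true of invariant Radon measures. Until \S\ref{sub:higher} we take $d=4$.

\subsection{A Reflection Group}
We recall some standard facts \cite{Vi}. Take finitely many unit spacelike vectors $\mathsf n$ with positive last coordinates, such that each pairwise product is either $-\cos(\pi/m)$ for an integer $m\ge2$, or at most $-1$. The reflections in these vectors generate a discrete Coxeter group, with labels $m$ and $\infty$ respectively, and with fundamental chamber $\{x:\ip x{\mathsf n}\le0\text{ for all }\mathsf n\}$. If $x$ is a vector in the chamber, then $gx-x$ is a non-negative combination of the $\mathsf n$ for every group element $g$. The stabilizer of $x$ is generated by the reflections in the walls containing it.

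Fix $\phi\in\{0,\pi/8\}$. The first value will give free groups, and the second will give groups without parabolics. Let $\omega_1,\omega_2,\omega_3\in\R^2$ be unit vectors with sum zero. Let $\Theta$ be generated by the reflections in the following eleven unit vectors of $\R^{4,1}=\R^2\oplus\R^2\oplus\R$, where $i=1,2,3$:
\begin{gather*}
\sC_i=\tfrac1{\sqrt3}(-2\omega_i;0,0;1),\\
\sX_i=\tfrac1{\sqrt3}(2\omega_i;\sqrt3,0;2),\qquad
\sX_0=(0;2\cos\phi,\sin\phi;\sqrt3\cos\phi),\\
\sY_i=\tfrac1{\sqrt3}(2\omega_i;0,\sqrt3;2),\qquad
\sY_0=(0;\sin\phi,2\cos\phi;\sqrt3\cos\phi).
\end{gather*}
For $\phi=0$ these are eleven walls of the ideal right-angled $24$-cell. The idea of removing walls from that polytope and deforming the rest is due to Kerckhoff and Storm \cite{KS}.

Let $\Pi\subset\HH^4$ be the plane on which the two middle coordinates vanish. Put
\[f_\pm=\tfrac1{\sqrt2}(0;1,\pm1;0),\qquad v=(\omega_3;0,0;1),\qquad\infty=[v]\in\partial\Pi.\]

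\begin{lemma}\label{lem:theta}
The group $\Theta$ is discrete and has the following properties.
\begin{enumerate}[leftmargin=*]
\item It is isomorphic to the reflection group of a finite volume polyhedron in $\HH^3$. This polyhedron is compact exactly when $\phi=\pi/8$.
\item The set $\Theta\Pi$ lies in the wedge $\{x:\ip x{f_+}\ge|\ip x{f_-}|\}$.
\item The stabilizer of $\infty$ is virtually generated by the product of the reflections in the tangent walls $\sC_1,\sC_2$. For each $T$, only finitely many $u\in\Theta v$ satisfy $|u|\le T$.
\item If $\phi=\pi/8$, every parabolic element has a non-trivial power conjugate to a power of the product of the reflections in two tangent walls.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\beta\ge5/3$ with $\beta+1=(\beta-1)(3\beta-1)\cos^2\phi$. Note that $\beta=5/3$ exactly when $\phi=0$. In $\R^{3,1}$, give the names $\sC_i,\sX_i,\sX_0$ to the unit multiples of
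\[(-2\sqrt\beta\,\omega_i;0;\sqrt{\beta+1}),\qquad(\sqrt{\beta+1}\,\omega_i;1;\sqrt\beta),\qquad(0;\sqrt\beta;1),\]
and obtain $\sY_i,\sY_0$ by negating the middle coordinate. Up to exchanging $\sX$ and $\sY$, the products are as follows, where $i\ne j$ lie in $\{1,2,3\}$.
\[
\begin{array}{c|c|c}
\text{pair}&\text{in }\R^{4,1}&\text{in }\R^{3,1}\\ \hline
\sX_i\sY_i,\ \sX_0\sX_i,\ \sX_i\sC_j&0&0\\
\sX_0\sC_i&-\cos\phi&-\cos\phi\\
\sX_i\sX_j&-1&(1-3\beta)/4\\
\sC_i\sC_j&-1&-(3\beta+1)/(3\beta-1)\\
\sX_i\sC_i&-2&-3\sqrt{\beta(\beta+1)/(6\beta-2)}\\
\sX_i\sY_j&-2&-3(\beta+1)/4\\
\sX_0\sY_i&\sin\phi-2\cos\phi&-\sqrt{2\beta/(\beta-1)}\\
\sX_0\sY_0&2\sin2\phi-3\cos^2\phi&-(\beta+1)/(\beta-1)
\end{array}
\]
All entries in the last six rows are at most $-1$. So both groups are discrete, with the same Coxeter presentation and with labels in $\{2,8,\infty\}$.

The edges of the polyhedron in $\HH^3$ are the pairs with finite label. It has the vertices $\sX_i\sY_i\sC_j$. If $\phi=0$ it also has the ideal vertices $\sX_0\sX_i\sC_l\sX_j$, where $\{i,j,l\}=\{1,2,3\}$. If $\phi=\pi/8$ it has instead the ordinary vertices $\sX_0\sX_i\sC_j$. The same holds with $\sY$ in place of $\sX$. Every edge has two ends in this list, which proves (1) by Vinberg's finite volume criterion \cite{Vi}.

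The three null vectors $(\omega_i;0,0;1)$ lie in the chamber of $\Theta$. They span an ideal triangle with sides in the walls $\sC_i$, whose images under the reflections in those walls tile $\Pi$. All eleven vectors have non-negative middle coordinates, so the same is true of every $\Theta$-translate of a point of the triangle. This is (2).

The walls containing $v$ are $\sC_1,\sC_2,\sX_3,\sY_3$, and they generate $D_\infty\times(\Z/2)^2$. This is also the stabilizer of $\infty$, since in a discrete group no loxodromic fixes a parabolic point. The chamber has finitely many sides, so $\Theta$ is geometrically finite and each parabolic point has a precisely invariant horoball \cite{Bo}. Disjoint horoballs form a locally finite family, and (3) follows.

For the same reason, the orbit of a null vector based at any parabolic point has an element with least last coordinate. That element lies in the chamber, since otherwise a generator would lower its last coordinate. Its stabilizer is an infinite Euclidean reflection group with labels in $\{2,8,\infty\}$, so two of its walls are tangent. If $\phi=\pi/8$, then $\Theta$ contains no $\Z^2$ by (1), and the stabilizer is virtually cyclic. This proves (4).
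\end{proof}

\subsection{Unwrapping the Cusp}
We use two results on $3$-manifolds. A finite volume hyperbolic reflection $3$-orbifold has a finite cover that fibers over the circle \cite{Ag}. For a fibered $3$-manifold, there is a non-empty open cone in real first cohomology all of whose integral classes come from fibrations \cite{Th}.

\begin{lemma}\label{lem:fiber}
There are a torsion-free finite index subgroup $\Theta_1<\Theta\cap G$ and a homomorphism $\chi:\Theta_1\to\Z$ whose kernel $W_1$ meets the stabilizer of $\infty$ trivially. If $\phi=0$, then $W_1$ is free of finite rank. If $\phi=\pi/8$, it is a closed surface group without parabolic elements.
\end{lemma}

\begin{proof}
Take a finite index subgroup $\Theta_1$ that is the fundamental group of an orientable fibered $3$-manifold. We may assume that it is normal and contained in $[\Theta,\Theta]$.

All finite labels are even, so $\Theta$ retracts onto the infinite dihedral group generated by the reflections in any two tangent walls. The retraction sends $\Theta_1$ into an infinite cyclic group. Hence, if $p$ is a conjugate of the product of these two reflections, $\Theta_1\cap\langle p\rangle$ has non-zero image in $H_1(\Theta_1;\R)$. These cyclic subgroups form finitely many $\Theta_1$-conjugacy classes, so some integral fibered class $\chi$ is non-zero on all of them. Its kernel is the fundamental group of a fiber. Now apply Lemma \ref{lem:theta}.
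\end{proof}

Write $\hgt=\hgt_v$. By Lemma \ref{lem:theta}(3), $\hgt$ is bounded on the $\Theta$-orbit of any compact set. Since $w\mapsto w^{-1}v$ is injective on $W_1$, the same statement gives
\begin{equation}\label{eq:finite}
\#\{w\in W_1:\hgt(wo)\ge\varepsilon\}<\infty\qquad\text{for every }\varepsilon>0.
\end{equation}
A horoball at $\infty$ embeds in $W_1\backslash\HH^4$, although $\infty$ is a limit point of $W_1$. The injectivity radius is thus unbounded on the convex core. In dimension three this is ruled out by tameness and Canary's theorem \cite{Ca}, which are the geometric input to \cite{La}.

\subsection{A Geodesic with Prescribed Excursions}
Let $S$ be the intersection of $\Theta_1$ with the group generated by the reflections in the $\sC_i$. It acts on $\Pi$ as an orientation-preserving lattice and fixes $f_\pm$. Choose a parabolic $t_0\in S$ fixing $\infty$ with $\chi(t_0)>0$. If $h\in S$ does not fix $\infty$ and $j$ is large, then $c_0=ht_0^j$ is hyperbolic and $\chi(c_0)>0$. For a large integer $k$ put $t=t_0^{k\chi(c_0)}$ and $c=c_0^{k\chi(t_0)}$, so that
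\[\chi(c)=\chi(t)>0.\]

As $k$ grows, the isometric circles of $c$ shrink to its two fixed points. So we can choose upper half-space coordinates in which $\partial\Pi=\R\cup\{\infty\}$, $t(x)=x+1$, and the following holds. There are disjoint closed intervals $I^\pm\subset(-\frac12,\frac12)$ such that $c$ maps the exterior of the half-disc over $I^-$ onto the half-disc over $I^+$. We rescale $v$ so that $\hgt$ is the height in these coordinates.

\begin{prop}\label{prop:geodesic}
For every $D>0$ there is a finite index subgroup $W<W_1$ with the following property. Given positive numbers $s_1^*,s_2^*,\dots$, there are a geodesic $\gamma\subset\Pi$ and elements $w_n\in W\cap S$ such that:
\begin{enumerate}[leftmargin=*]
\item The endpoints of $\gamma_n=w_n\gamma$ satisfy $0<p_n<q_n$ and $p_{n+1}\ge100^nq_n$. The numbers
\[s_n=\log\frac{p_n^2+q_n^2}{(q_n-p_n)^2}>0\]
satisfy $|s_n-s_n^*|\le2^{-n}$.
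\item The height is bounded on the union of all other $W$-translates of $\gamma$.
\item We have $d(\gamma,w\gamma)\ge D$ for all $w\in W\smallsetminus\{1\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\FF\subset\Pi$ be the strip over $[-\frac12,\frac12]$ with the two open half-discs removed. It is a fundamental polygon for the free group $\langle c,t\rangle$. Let $\FF_H$ be the set of points of $\FF$ of height at most $H$ that lie in the convex hull of the limit set of $\langle c,t\rangle$. This set is compact.

\emph{The subgroup.} Choose $H_0\ge1$ so that $\{\hgt>H_0\}$ is precisely invariant in $\Theta$. Let $H_1\ge H_0$ bound the height on $\Theta\FF_{H_0}$, and put $H_2=e^DH_1$. The set
\[\Xi_0=\{g\in\Theta_1:d(\FF_{H_2},g\FF_{H_2})\le D\}\]
is finite. Let $\Xi$ be the finite set of products $gh$, where $g\in\Xi_0$ and $h$ is a word in $c^{\pm1},t^{\pm1}$ of length at most $\max_{\Xi_0}|\chi|$. By residual finiteness, $\Theta_1$ has a normal subgroup $\Theta_2$ of finite index $m$ with $\Theta_2\cap\Xi=\{1\}$. Put $W=W_1\cap\Theta_2$.

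\emph{The geodesic.} Take multiples $0<P_1<Q_1<P_2<\cdots$ of $m$ with $P_{n+1}\ge4e^D100^nQ_n$. Define $g_i$ for $i\in\Z$ by $g_0=1$ and
\[g_{i+1}=\begin{cases}g_it&\text{if }P_n\le i<Q_n\text{ for some }n,\\ g_ic&\text{otherwise.}\end{cases}\]
This bi-infinite word is reduced, and $c$ occurs infinitely often in both directions. It is therefore the cutting sequence of a geodesic $\gamma$, which has endpoints in the limit set of $\langle c,t\rangle$ and passes through the tiles $g_i\FF$ in order.

Put $w_n=t^{P_n}g_{P_n}^{-1}$. This is a word in $c^m$ and $t^m$, and $\chi(g_i)=i\chi(t)$, so $w_n\in W$. Moreover $w_n=t^ig_i^{-1}$ for $P_n\le i\le Q_n$. Thus $\gamma_n$ passes through the tiles
\[t^{P_n}c^{-1}\FF,\quad t^{P_n}\FF,\ \dots,\ t^{Q_n}\FF,\quad t^{Q_n}c\FF,\]
and its endpoints satisfy $p_n\in P_n+I^-$ and $q_n\in Q_n+I^+$. In particular $p_{n+1}\ge e^D100^nq_n$, so distinct $\gamma_n$ are at distance at least $D$.

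Choosing $P_n$ large and then choosing $Q_n$, we can make $q_n/p_n$ as close as we like to any number in $(1,\infty)$. The function $\log\bigl((1+x^2)/(x-1)^2\bigr)$ maps $(1,\infty)$ onto $(0,\infty)$, so we can arrange (1).

\emph{Proof of (2).} For $z\in\gamma\cap g_i\FF$ write $\bar z=g_i^{-1}z$. If $i$ lies in no interval $[P_n,Q_n]$, then $g_i^{-1}\gamma$ joins $I^-$ to $I^+$ and $\hgt(\bar z)<1$. Otherwise $w_nz=t^i\bar z$. Hence
\begin{equation}\label{eq:high}
\hgt(\bar z)>1\quad\Longrightarrow\quad\hgt(w_nz)=\hgt(\bar z)\text{ for some }n.
\end{equation}
Suppose that $w\in W$ and $\hgt(wz)>H_1$. Then $\hgt(\bar z)>H_0$, so $wz$ and $w_nz$ both lie in the precisely invariant horoball. Thus $ww_n^{-1}$ fixes $\infty$, and $w=w_n$. This proves (2), with the bound $H_1$.

\emph{Proof of (3).} Suppose that $d(z,wz')<D$, where $w\in W$, $z\in\gamma\cap g_i\FF$ and $z'\in\gamma\cap g_j\FF$. If $\hgt(\bar z)>H_2$, then \eqref{eq:high} gives $\hgt(w_nwz')>H_1$ for some $n$. By the previous paragraph $w_nw=w_{n'}$ for some $n'$. Then $d(\gamma_n,\gamma_{n'})<D$, so $n=n'$ and $w=1$. The case $\hgt(\bar z')>H_2$ is symmetric.

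In the remaining case $g=g_i^{-1}wg_j$ belongs to $\Xi_0$. Since $\chi(g)=(j-i)\chi(t)$, the word $g_j^{-1}g_i$ has length at most $|\chi(g)|$. Therefore $g_i^{-1}wg_i=g\,g_j^{-1}g_i$ lies in $\Xi\cap\Theta_2$, and again $w=1$.
\end{proof}

\section{Weaving}

\subsection{The Half-Turn}
For a geodesic $\ell\subset\HH^4$, the orthogonal complement $\ell^\perp\subset\R^{4,1}$ is a Euclidean $3$-space. Let $\pi_\ell$ be the nearest point projection to $\ell$. For $x\in\HH^4\cup\partial\HH^4$ outside the closure $\bar\ell$, let $\theta_\ell(x)$ be the normalized component of $x$ in $\ell^\perp$. It is the direction of the perpendicular from $\ell$ to $x$.

Let $\gamma\subset\Pi$ be a geodesic, with unit normal $e$ in $\Pi$. Then $e,f_-,f_+$ is an orthonormal basis of $\gamma^\perp$. Define an involution $r\in G$ by letting it fix $\gamma$ pointwise and setting
\[re=f_-,\qquad rf_-=e,\qquad rf_+=-f_+.\]
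In the unit sphere of $\gamma^\perp$ consider the compact sets
\[K=\{\theta:\ip\theta{f_+}\ge|\ip\theta{f_-}|\},\qquad rK=\{\theta:\ip\theta{f_+}\le-|\ip\theta e|\}.\]
They are disjoint, since a common point would be orthogonal to all three basis vectors. Let $3\delta>0$ be their angular distance. It does not depend on $\gamma$. Fix constants
\[\kappa=\log\frac8{1-\cos\delta},\qquad D\ge2\kappa+1\quad\text{with}\quad5e^{\kappa-2D}\le\sin^2(\delta/2).\]

From now on $W$ and $\gamma$ are given by Proposition \ref{prop:geodesic} for this $D$. The sequence $(s_n^*)$ is arbitrary in this section. Let $\mathcal L=\{w\gamma:w\in W\}$, and choose $o\in\Pi$ on no member of $\mathcal L$. For $\ell=w\gamma$ put
\[r_\ell=wrw^{-1},\qquad U_\ell=\{x\notin\bar\ell:\angle(\theta_\ell(x),wK)\le\delta\},\qquad V_\ell=r_\ell U_\ell.\]
These sets include ideal points. By Lemma \ref{lem:theta}(2), \emph{every point of $\Theta\overline\Pi$ outside $\bar\ell$ belongs to $U_\ell$.} This applies to the orbit $Wo$ and to the other members of $\mathcal L$ with their endpoints. It also applies to $\infty$, because $\ell$ has bounded height.

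\begin{lemma}\label{lem:turn}
Let one of $x,y\in\HH^4$ lie in $U_\ell$ and the other in $V_\ell$, and put $q=\pi_\ell(x)$. Then
\begin{equation}\label{eq:turn}
d(x,y)\ge d(x,q)+d(q,y)-\kappa.
\end{equation}
If $y$ is replaced by an ideal point $[u]$, then
\begin{equation}\label{eq:turnideal}
\hgt_u(x)\le e^{\kappa-d(x,q)}\hgt_u(q).
\end{equation}
Moreover, $V_{\ell'}\subset U_\ell$ for distinct $\ell,\ell'\in\mathcal L$.
\end{lemma}

\begin{proof}
Let $a,b$ be the distances from $x,y$ to $\ell$, and let $h$ be the distance between their projections. The angle between $\theta_\ell(x)$ and $\theta_\ell(y)$ is at least $\delta$, so
\[\cosh d(x,y)\ge\cosh a\cosh b\cosh h-\sinh a\sinh b\cos\delta\ge e^{a+b+h-\kappa}.\]
This gives \eqref{eq:turn}. Letting $y$ tend to $[u]$ along a perpendicular to $\ell$ gives \eqref{eq:turnideal}.

For the last assertion take $x\in V_{\ell'}\cap\HH^4$, and put $y=\pi_\ell(x)$ and $z=\pi_{\ell'}(y)$. Then $d(y,z)\ge D$, and \eqref{eq:turn} gives $d(y,x)\ge d(y,z)+d(z,x)-\kappa\ge1$. By the law of cosines, the angle $\psi$ at $y$ in the triangle $xyz$ satisfies
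\[\sin^2(\psi/2)\le\frac{\cosh d(z,x)}{2\sinh d(y,x)\sinh d(y,z)}\le5e^{\kappa-2D}.\]
Hence $\psi\le\delta$. The initial direction of $[y,x]$ is $\theta_\ell(x)$. The initial direction of $[y,z]$ projects in $\ell^\perp$ to a positive multiple of $\theta_\ell(z)$, and this projection does not increase its angle with $\theta_\ell(x)$. Writing $\ell=w\gamma$, we have $\theta_\ell(z)\in wK$ because $z\in\Theta\Pi$. So $x\in U_\ell$. An ideal point of $V_{\ell'}$ is not an endpoint of $\ell$, and lies in $U_\ell$ by continuity.
\end{proof}

Each element of the abstract free product $W*\langle r\rangle$ has a unique \emph{normal form}
\[g=r_{\ell_1}\cdots r_{\ell_k}w,\qquad w\in W,\quad\ell_j\ne\ell_{j+1}.\]
Lemma \ref{lem:turn} shows by induction that $go\in V_{\ell_1}$ when $k\ge1$.

\begin{lemma}\label{lem:length}
Let $g$ be as above with $k\ge1$, and let $y\in\Theta\Pi$. There is a path from $y$ to $wo$ that meets $\ell_1,\dots,\ell_k$ in order and has length at most $2(d(y,go)+\kappa)$.
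\end{lemma}

\begin{proof}
Put $y_0=y$ and $y_j=\pi_{\ell_j}(y_{j-1})$. Put $x_j=r_{\ell_j}\cdots r_{\ell_k}wo\in V_{\ell_j}$ and $x_{k+1}=wo$. Since $r_{\ell_j}$ fixes $y_j$, inequality \eqref{eq:turn} gives
\[d(y_{j-1},x_j)\ge d(y_{j-1},y_j)+d(y_j,x_{j+1})-\kappa.\]
(If $y\in\ell_1$, the case $j=1$ is trivial.) Let $\Lambda$ be the length of the broken geodesic $y_0,\dots,y_k,wo$. Summing, we get $d(y,go)\ge\Lambda-k\kappa$. Also $\Lambda\ge(k-1)D\ge2(k-1)\kappa$, so $d(y,go)\ge\Lambda/2-\kappa$.
\end{proof}

\begin{prop}\label{prop:discrete}
The group $\widehat\Gamma=\langle W,r\rangle$ is discrete and equals $W*\langle r\rangle$. Its parabolic elements are conjugate into $W$.
\end{prop}

\begin{proof}
If $k\ge1$ then $go\in V_{\ell_1}$ while $o\in U_{\ell_1}$, so the free product embeds. By Lemma \ref{lem:length}, a bound on $d(o,go)$ bounds $k$, $d(o,wo)$ and every $d(o,\ell_j)$. This leaves finitely many choices of $g$. Finally, if $g$ is not conjugate into a factor, the number of letters $r_\ell$ in $g^n$ grows linearly. By the same lemma so does $d(o,g^no)$, and $g$ is loxodromic.
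\end{proof}

Our group in dimension four is the index two subgroup
\[\Gamma_4=W*rWr<\widehat\Gamma,\]
which consists of the elements with $k$ even.

\subsection{The Loom and Its Slack}
Put $r_n=r_{\gamma_n}$ and $L=\langle r_1,r_2,\dots\rangle$. Let $\Sigma\supset\Pi$ be the hyperplane orthogonal to $f_+$, and identify $\partial\Sigma$ with $\C\cup\{\infty\}$. Since $w_n$ fixes $f_\pm$, the involution $r_n$ preserves $\Sigma$. It acts there as the reflection in a plane that contains $\gamma_n$ and makes an angle $\pi/4$ with $\Pi$.

On $\partial\Sigma$ it is therefore the inversion in the boundary of a closed disc $B_n$, with center and radius
\[\zeta_n=\tfrac12(p_n+q_n)\pm\tfrac i2(q_n-p_n),\qquad\rho_n=(q_n-p_n)/\sqrt2.\]
We have $|\zeta_n|^2/\rho_n^2=e^{s_n}$ and $|\zeta_n|^2-\rho_n^2=p_nq_n$. As $\rho_n<|\zeta_n|\le q_n$, it follows that
\begin{equation}\label{eq:discs}
B_n\subset\{\xi\in\C:p_n/2\le|\xi|\le2q_n\}.
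\end{equation}
In particular the discs are disjoint. The number $s_n$ plays the role of the slack of a crossing in \cite{DFLM}.

\begin{lemma}\label{lem:heights}
For every $\lambda\in L$ and $x\in\Theta\Pi$ we have $\hgt_{\lambda v}(x)\le e^\kappa\hgt(x)$.
\end{lemma}

\begin{proof}
If a point of $\Sigma$ lies on or outside the hemisphere over $B_n$, then $r_n$ does not increase its height, and its image lies outside all the other hemispheres. By induction on word length, $\hgt_{\lambda v}(q)=\hgt(\lambda^{-1}q)\le\hgt(q)$ for every $q\in\bigcup_n\gamma_n$.

Now let the reduced word $\lambda$ begin with $r_n$, so that $[\lambda v]\in V_{\gamma_n}$. We may assume $x\notin\gamma_n$. With $q=\pi_{\gamma_n}(x)$, inequality \eqref{eq:turnideal} gives
\[\hgt_{\lambda v}(x)\le e^{\kappa-d(x,q)}\hgt(q)\le e^\kappa\hgt(x).\qedhere\]
\end{proof}

For $z\in\C$ let $v_z$ be the null vector based at $z$ with $\ip{v_z}v=-1$. Then
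\[\ip{v_z}{v_{z'}}=-\tfrac12|z-z'|^2,\qquad r_nv_z=\frac{|z-\zeta_n|^2}{\rho_n^2}\,v_{r_n(z)}.\]
On null vectors $u$ based in $\partial\Sigma\smallsetminus\{0\}$ we use the coordinates $\xi=[u]$ and $\sigma(u)=\log(-\ip u{v_0})$. Thus $e^\tau v$ has coordinates $(\infty,\tau)$, and $e^{\sigma(u)}$ is at most a constant times $|u|$. From $\ip{r_nu}{v_0}=\ip u{r_nv_0}$ we obtain, for $\xi\notin B_n$,
\[\sigma(r_nu)=\sigma(u)+s_n+2\log|1-r_n(0)/\xi|.\]
Here $r_n(0)\in B_n$. If $\xi\in B_{n'}$, then by \eqref{eq:discs} the ratio $|r_n(0)/\xi|$ is at most $4\cdot100^{-n}$ when $n'>n$, and at least $100^{n-1}/4$ when $n'<n$. So a non-empty reduced word $\lambda=r_{n_1}\cdots r_{n_k}$ satisfies
\begin{equation}\label{eq:slack}
\sigma(\lambda v)=\sum_{j=1}^ks_{n_j}+\sum_{j=1}^{k-1}\varepsilon_j,\qquad
\begin{cases}|\varepsilon_j|\le2^{-n_j}&\text{if }n_j<n_{j+1},\\ \varepsilon_j\ge n_j&\text{if }n_j>n_{j+1}.\end{cases}
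\end{equation}
Call $\lambda$ \emph{increasing} if $n_1<\dots<n_k$. In that case
\begin{equation}\label{eq:increasing}
[\lambda v]\in B_{n_1},\qquad\Bigl|\sigma(\lambda v)-\sum_js_{n_j}\Bigr|\le2^{1-n_1}.
\end{equation}
Let $Z_n$ be the set of increasing words with all indices at least $n$, together with the empty word. Let $Z_n^{\rm ev}\subset\Gamma_4$ be the subset of words of even length.

\subsection{The Weaving Lemma}
The next statement is the key to the paper. On any bounded part of the light cone, it reduces the whole orbit of $v$ to finitely many copies of the increasing words.

\begin{lemma}[Weaving Lemma]\label{lem:weaving}
Let $\Gamma=\Gamma_4$. For all $T>0$ and $n\ge1$ there is a finite set $\Phi\subset\Gamma$ such that
\[\{g\in\Gamma:|gv|\le T\}\subset\Phi Z_n^{\rm ev}.\]
In particular $\inf_{g\in\Gamma}|gv|>0$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to $L$.} Suppose $|gv|\le T$. Split the normal form of $g^{-1}$ as $g^{-1}=\lambda^{-1}h$, where $\lambda\in L$ and $h=r_{\ell_1}\cdots r_{\ell_k}w$, with either $k=0$ or $\ell_1\notin\{\gamma_1,\gamma_2,\dots\}$. Put $u=\lambda v$. Then $gv=h^{-1}u$, so $\hgt_u(ho)\ge1/T$. We claim that $h$ lies in a finite set depending only on $T$.

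If $k=0$, this follows from Lemma \ref{lem:heights} and \eqref{eq:finite}. Otherwise $ho\in V_{\ell_1}$. The point $[u]$ equals $\infty$ or lies in some $V_{\gamma_j}$, so it lies in $U_{\ell_1}$. With $q=\pi_{\ell_1}(ho)$, inequality \eqref{eq:turnideal} and Lemma \ref{lem:heights} give
\[1/T\le e^{2\kappa-d(ho,q)}\hgt(q).\]
This bounds $\hgt(q)$ from below. It also bounds $d(ho,q)$ from above, because $\hgt(q)$ is bounded above by Proposition \ref{prop:geodesic}(2). Lemma \ref{lem:length} now bounds $d(q,wo)$. Hence $\hgt(wo)$ is bounded below, and $w$ lies in a finite set by \eqref{eq:finite}. Therefore
\[d(o,ho)\le d(o,wo)+d(wo,q)+d(q,ho)\]
is bounded, and the claim follows from discreteness.

\emph{Step 2: reduction to increasing words.} We have $g=h^{-1}\lambda$, and by Step 1 the number $\sigma(\lambda v)$ is bounded above in terms of $T$. Write $\lambda=r_{n_1}\cdots r_{n_l}$ as a reduced word, and let $J=\{j:n_j>n_{j+1}\}$. The word consists of $|J|+1$ increasing runs, and the errors $\varepsilon_j$ within one run have sum at least $-1$. By \eqref{eq:slack},
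\[\sigma(\lambda v)\ge\sum_{j\in J}(n_j-1)-1.\]
Since $n_j\ge2$ for $j\in J$, this bounds both $|J|$ and the last index of each run other than the final one. So there are only finitely many possibilities for the part of $\lambda$ before its final run.

Absorb that part, and the letters of the final run with index at most $n$, into $h^{-1}$. We obtain $g=g'\lambda'$ with $g'$ in a finite set and $\lambda'\in Z_{n+1}$. If $\lambda'$ has odd length, write $g=(g'r_n)(r_n\lambda')$ instead. The second factor now lies in $Z_n^{\rm ev}$, and so the first lies in $\Gamma$.

The last assertion follows because $\sigma\ge-1$ on $Z_1v$.
\end{proof}

\subsection{Higher Dimensions}\label{sub:higher}
For $d>4$, extend the action of $\widehat\Gamma$ to $\R^{d,1}$ by the identity on the orthogonal complement of $\R^{4,1}$.

\begin{prop}\label{prop:higher}
For every $d\ge4$ there is a Zariski dense discrete group $\Gamma_d=\Gamma_4*\Upsilon<\SO^\circ(d,1)$, with $\Upsilon$ free of finite rank, for which Lemma \ref{lem:weaving} holds. If $\phi=0$ it is free of finite rank. If $\phi=\pi/8$ it is finitely presented, torsion-free and has no parabolic elements.
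\end{prop}

\begin{proof}
A non-elementary discrete subgroup whose limit set lies in no proper round subsphere is Zariski dense (see \cite{CG}). The eleven vectors span $\R^{4,1}$ and have connected Coxeter diagram, so $\Theta$ acts irreducibly. Its limit set, which is also that of $W$, therefore lies in no proper subsphere of $\partial\HH^4$. So for $d=4$ we take $\Upsilon$ trivial.

Let $d>4$. Choose a closed half-space $\mathcal H\subset\HH^d$ whose closure in $\HH^d\cup\partial\HH^d$ misses the closure of $\HH^4$ and its own non-trivial $\Gamma_4$-translates. Let $\Upsilon$ be a classical Schottky group whose defining half-spaces lie strictly inside $\mathcal H$ and whose limit set lies in no proper subsphere. By Klein's combination theorem $\Gamma_d=\Gamma_4*\Upsilon$ is discrete, and its parabolics are conjugate into $\Gamma_4$.

The Gromov products at $o$ between points of $\mathcal H$ and points of $\partial\HH^4$ are bounded. Hence there is a constant $C$ with
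\[\hgt_u(x)\le Ce^{-d(o,x)}/|u|\qquad(x\in\mathcal H,\ [u]\in\partial\HH^4).\]
Suppose that $g\in\Gamma_d\smallsetminus\Gamma_4$ and $|gv|\le T$. Write $g=h^{-1}g_0$, where $g_0\in\Gamma_4$ and the reduced word $h$ begins in $\Upsilon$. Then $ho\in\mathcal H$, so $1/T\le Ce^{-d(o,ho)}/|g_0v|$. As $|g_0v|$ is bounded below, $h$ lies in a finite set. Also $|g_0v|\le CT$, and we apply Lemma \ref{lem:weaving} to $g_0$.

The remaining assertions follow from Lemma \ref{lem:fiber} and Proposition \ref{prop:discrete}.
\end{proof}

In the rest of the paper $d\ge4$ is arbitrary, $\Gamma=\Gamma_d$, and $x_0\in\Gamma\backslash G$ is the identity coset. We write $\OO$ for the closure of $\Gamma v$ in $\V$.

\section{Minimal Orbit Closures}

In this section we take $s_n^*=2^{-n}$, so that $\sum s_n<\infty$.

\begin{theorem}\label{thm:minimal}
The set $F=\overline{x_0N}$ is $N$-minimal and meets no closed $MN$-orbit. Moreover $FMa_\tau\cap FM=\emptyset$ for all $\tau\ne0$, and $F\subsetneq\mathcal E$.
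\end{theorem}

\begin{proof}
Let $\KK_n$ be the closure of $Z_nv$. By \eqref{eq:increasing} and summability, the sets $\KK_n$ are compact and shrink to $\{v\}$. In particular $r_jv\to v$. If $\lambda\in Z_n$ has odd length, then $\lambda v=\lim_j\lambda r_jv\in\OO$. So $\KK_n\subset\OO$, and the Weaving Lemma gives
\begin{equation}\label{eq:cover}
\OO=\Gamma\KK_n\qquad\text{for every }n.
\end{equation}
Every orbit in $\OO$ therefore has $v$ in its closure, and $\OO$ is $\Gamma$-minimal.

The points $r_jv\ne v$ show that $v$ is not isolated in $\OO$. Since its orbit is dense, $\OO$ has no isolated points and is uncountable. Hence no $\Gamma$-orbit in $\OO$ is closed. Next, $e^\tau\OO$ is also minimal. For $\tau\neq0$ it differs from $\OO$, because $\inf_{\OO}|u|$ is positive. Thus
\begin{equation}\label{eq:disjoint}
e^\tau\OO\cap\OO=\emptyset\qquad(\tau\ne0).
\end{equation}
The closed set $FM$ corresponds to $\OO$, and $A$ acts on $\V$ by scaling. The set $\mathcal E$ is closed, $MAN$-invariant and contains $x_0$. This proves all the assertions except $N$-minimality.

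Let $F'\subset F$ be non-empty, closed and $N$-invariant. Then $F'M=FM$ by the minimality of $\OO$, so $x_0\in F'm$ for some $m\in M$. As $M$ normalizes $N$, we get $F\subset F'm\subset Fm$. The set $\{m'\in M:Fm'\subset F\}$ contains $m^{-1}$. It is a closed subsemigroup of a compact group, hence a group. So $F'm=Fm=F$, and $F'=F$.
\end{proof}

\subsection{Invariant Measures}

\begin{theorem}\label{thm:measure}
The set $F$ supports an $N$-invariant ergodic Radon measure $\mu$. It is conservative and infinite, vanishes on every $MN$-orbit, and satisfies $\mu a_\tau\perp\mu$ for all $\tau\ne0$. Its average over $M$ is the only $MN$-invariant Radon measure on $FM$, up to scale.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:existence}, $F$ carries an $N$-invariant Radon measure. Almost all of its ergodic components are Radon, and we let $\mu$ be one of them. It is singular to $\mu a_\tau$ by Theorem \ref{thm:minimal}.

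The $M$-average of $\mu$ corresponds to a $\Gamma$-invariant Radon measure on $\OO$. An atom of that measure would have a locally finite, hence closed, orbit. There are no such orbits, so $\mu$ vanishes on every $MN$-orbit. An ergodic dissipative measure is carried by one orbit, so $\mu$ is conservative.

If $\mu$ were finite, then by Ratner's theorem \cite{Ra} its support would be a closed orbit of a closed connected group $H\supset N$. Such a group equals $G$ or lies in $MAN$. Theorem \ref{thm:minimal} would force $H\subset MN$, which we have excluded.

It remains to prove uniqueness. By \eqref{eq:discs} we have $\KK_n=\KK_{n+1}\sqcup r_n\KK_{n+1}$. Hence $\KK_1$ is the disjoint union of the $2^n$ compact sets $\lambda\KK_{n+1}$, where $\lambda$ runs over the increasing words in $r_1,\dots,r_n$, including the empty one. Since $r_{n+1}$ preserves $\KK_{n+1}$, each piece is a $\Gamma$-translate of $\KK_{n+1}$.

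In the coordinate $1/\xi$, each $r_j$ is the inversion in a bounded disc, and is $1$-Lipschitz outside that disc. So in this coordinate the base points of each piece form a set of diameter at most $4/p_{n+1}$. By \eqref{eq:disjoint}, the base point map is injective on the compact set $\KK_1$. Therefore $\KK_1$ is homeomorphic to $\{0,1\}^{\mathbb N}$, with the pieces as cylinders. Any $\Gamma$-invariant Radon measure on $\OO$ gives equal mass to cylinders of equal length, and so restricts on $\KK_1$ to a multiple of the fair coin-tossing measure. By \eqref{eq:cover}, this restriction determines it.
\end{proof}

Proposition \ref{prop:higher} and Theorems \ref{thm:minimal} and \ref{thm:measure} prove part (1) of the main theorem.

\section{Fractional Hausdorff Dimension}

Let $E\subset[1,2]$ be non-empty and compact. We now choose $s_n^*\in E$ so that the set of subsequential limits of $(s_n^*)$ is $E$. The same then holds for $(s_n)$, and $s_n\ge1/2$. Write $jE$ for the $j$-fold sumset, with $0E=\{0\}$. The following is the finitely generated counterpart of the description of distal loom surfaces in \cite[\S3]{DFLM}.

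\begin{theorem}\label{thm:distal}
We have $\displaystyle\OO=\bigcup_{j\ge0}\Gamma r^j\{e^\tau v:\tau\in jE\}$.
\end{theorem}

\begin{proof}
Let $\tau\in jE$. Choose indices $n_1<\dots<n_j$ with $n_1\to\infty$ and $s_{n_1}+\dots+s_{n_j}\to\tau$. The elements $r^jr_{n_1}\cdots r_{n_j}$ belong to $\Gamma$. By \eqref{eq:increasing} their images of $v$ converge to $r^je^\tau v$.

Conversely, by the Weaving Lemma each point of $\OO$ is a limit of points $g\lambda_iv$, with $g\in\Gamma$ fixed and $\lambda_i\in Z_1^{\rm ev}$. Since $s_n\ge1/2$, the words $\lambda_i$ have bounded length by \eqref{eq:increasing}. Along a subsequence $\lambda_i=\lambda\lambda_i'$, where $\lambda$ is fixed and $\lambda_i'$ consists of $j$ letters whose indices all tend to infinity. Along a further subsequence $\lambda_i'v\to e^\tau v$ with $\tau\in jE$. The length of $\lambda$ has the parity of $j$, so $g\lambda\in\Gamma r^j$.
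\end{proof}

For each $\alpha\in[0,1]$ there is a non-empty compact $E\subset[1,2]$ with $\dim_{\rm H}jE=\alpha$ for all $j\ge1$ \cite{Ko,SS}. For this choice, Theorem \ref{thm:distal} gives $\dim_{\rm H}\OO=\alpha$. The map $G/M\to\V$ is a smooth bundle with fiber $\R^{d-1}$, and the preimage of $\OO$ is the lift of the closure of the horosphere through $x_0$. That closure therefore has dimension $d-1+\alpha$. This proves part (2) of the main theorem.

\appendix
\section{Existence of an Invariant Measure}

The following known fact rests on subexponential growth; compare \cite[Lemma 2.2]{KMR}, which is used for the same purpose in \cite{DFLM}. We include the short proof.

\begin{prop}\label{prop:existence}
A continuous minimal action $(x,b)\mapsto x\cdot b$ of $\R^k$ on a non-empty locally compact second countable Hausdorff space $X$ preserves a non-zero Radon measure.
\end{prop}

\begin{proof}
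Fix $x\in X$ and $0\le f\in C_c(X)$ with $f(x)>0$. For $\psi\in C_c(X)$ put $I_\psi(T)=\int_{|b|\le T}\psi(x\cdot b)\,db$. The function $I_f$ is positive, non-decreasing and $O(T^k)$. So for each $j\ge1$ there is $T_j>j$ with
\[I_f(T_j+j)\le(1+1/j)\,I_f(T_j-j).\]
Put $\mu_j(\psi)=I_\psi(T_j)/I_f(T_j)$. By minimality, $|\psi|$ is bounded by a sum of finitely many translates of $f$, say $l$ of them. Let $\psi'$ be a translate of $\psi$. For all large $j$ we have $|\mu_j(\psi)|\le2l$ and
\[|\mu_j(\psi')-\mu_j(\psi)|\le l\,\frac{I_f(T_j+j)-I_f(T_j-j)}{I_f(T_j)}\le\frac lj.\]
A limit of the $\mu_j$ along a non-principal ultrafilter is thus an invariant positive functional on $C_c(X)$ that takes the value $1$ on $f$.
\end{proof}

\end{document}
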